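# A covering argument for the quadratic growth of recurrent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guivarc'h and Raja proved that a closed subgroup of a finite product of linear groups over local fields has at most quadratic growth if it carries an adapted recurrent random walk, and they described the compactly generated groups of this kind. We give a short, self-contained proof. The random walk is used only once: a covering argument, valid in every locally compact group, shows that recurrence rules out cubic volume growth. The rest is linear algebra and Euclidean geometry. Combined with theorems of Losert, the same argument removes the linearity assumption and proves the quadratic growth conjecture of Guivarc'h and Keane.

## 1. Introduction

Groups are locally compact and second countable, $m$ is a left Haar measure, and homomorphisms and actions are continuous. A homomorphism is *proper* if preimages of compact sets are compact.

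A probability measure $\mu$ on $G$ is *adapted* if its support generates a dense subgroup. It is *recurrent* if the random walk with law $\mu$ almost surely visits each neighbourhood $U$ of $e$ infinitely often. In that case $\sum_k\mu^{*k}(U)=\infty$, by the Borel–Cantelli lemma. The group $G$ is *recurrent* if it carries an adapted recurrent measure. It has *at most quadratic growth* if $m(W^n)=O(n^2)$ for every compact neighbourhood $W$ of $e$. Let $\mathbb G_2=\mathbb R^2\rtimes O(2)$ be the group of motions of the plane.

**Theorem 1** (Guivarc'h–Raja [GR, Theorem 1]). *Let $G$ be a closed subgroup of a finite product $\prod_i GL(d_i,\mathbb F_i)$, where the $\mathbb F_i$ are local fields. If $G$ is recurrent, then $G$ has at most quadratic growth. If in addition $G$ is compactly generated, then $G$ has a compact normal subgroup $K$ and a subgroup $H\supset K$ of finite index such that $H/K$ is isomorphic to a closed subgroup of $\mathbb G_2$.*

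### Previous work

Guivarc'h and Keane [GK] conjectured that a group is recurrent if and only if it has at most quadratic growth. Baldi [Ba] proved this for connected groups, building on [GKR]. Varopoulos proved it for finitely generated groups, using Gromov's polynomial growth theorem (see [VSC]). Raja [Ra] proved it for $p$-adic Lie groups.

The only earlier proof of Theorem 1 that I know is the one in [GR]. It first shows that closed subgroups of recurrent groups are unimodular, using Lin's theorem on invariant Radon measures [Li]. It then reduces to real Lie groups through the theory of contraction groups [BW, JR]. It ends with a case analysis resting on the theorems of Varopoulos and Baldi and on the results of [GKR] for nilpotent and two-step solvable groups.

### What is new

Our proof uses none of these results. It needs neither Gromov's theorem nor the structure theory of locally compact groups. Beyond basic analysis and linear algebra, it uses only the first properties of nilpotent Lie groups, recalled in Section 5.

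Call $G$ *subcubic* if
$$\liminf_{n\to\infty} \frac{m(W^n)}{n^3}=0$$
for every compact symmetric neighbourhood $W$ of $e$. The new step is the following.

**Theorem 2.** *Every recurrent group is subcubic.*

For measures with a density, bounds of this kind are classical [VSC]. The difficulty is that $\mu$ may be singular, for instance finitely supported. Then the walk only controls translations by elements of a dense subgroup, with no uniformity on compact sets, so one cannot average over balls. We average instead over Cantor-like sets, each a finite disjoint union of translates of the previous one.

Section 2 proves Theorem 2. Sections 3–6 deduce Theorem 1 from the volume bound alone. Section 7, which is not needed for Theorem 1, quotes theorems of Losert to obtain the general case of the conjecture, which I have not found in the literature.

**Corollary 3.** *Every recurrent group has at most quadratic growth. If it is compactly generated, its quotient by some compact normal subgroup is isomorphic to a closed subgroup of $\mathbb G_2$.*

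Several ingredients are classical, although we prove them all. Lemma 4 is a standard Dirichlet form computation (compare [BLP]). Lemma 5 combines Ruzsa's covering argument [Ru] with averaging in the spirit of [CS]. Lemma 7 is the usual free semigroup argument (compare [Ro]), and Lemma 8 is Furstenberg's argument [Fu]. The block triangular groups of Proposition 9 appear in [CG]. Lemma 10 uses the familiar device of an energy-minimizing base point.

## 2. Recurrence rules out cubic growth

Fix a compact symmetric neighbourhood $W$ of $e$ and put $v(n)=m(W^n)$. The group acts isometrically on the real Hilbert space $L^2(G,m)$ by $(gf)(x)=f(g^{-1}x)$. Only left invariance of $m$ is used in this section.

**Lemma 4.** *If $G$ is recurrent, there are $f_j\in L^2(G)$ with $\int_W f_j\,dm=1$ such that the subgroup*
$$D=\{g\in G:\ \|gf_j-f_j\|\to0\}$$
*is dense in $G$.*

*Proof.* Let $\mu$ be adapted and recurrent. The operator $Pf=\int gf\,d\mu(g)$ is a contraction that preserves nonnegative functions. For $0<r<1$ put
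$$u=\sum_{k\ge0}r^kP^k1_W,\qquad t=\langle u,1_W\rangle=\sum_{k\ge 0} r^k\int m(gW\cap W)\,d\mu^{*k}(g).$$
The function $g\mapsto m(gW\cap W)$ is bounded below by a positive constant near $e$. So recurrence gives $t\to\infty$ as $r\to1$. Since $u\geq 0$ and $u-rPu=1_W$,
$$\int\|gu-u\|^2\,d\mu(g)=2\langle u-Pu,u\rangle\le2\langle u-rPu,u\rangle=2t .$$
Choose $r$ so that $t\ge 2^j$, and put $f_j=u/t$. Then $\int_Wf_j\,dm=1$ and
$$\int\sum_{j\ge1}\|gf_j-f_j\|^2\,d\mu(g)\le\sum_{j\geq 1}2^{1-j}<\infty .$$
Hence $\mu(D)=1$. The set $D$ is a subgroup by the triangle inequality, so it is dense because $\mu$ is adapted. ∎

**Lemma 5.** *Suppose that $v(n)\ge cn^3$ for some $c>0$ and all $n\geq1$. Let $S\subset G$ be a finite set with $W^2\subset SW$. Then there is a constant $\kappa$ such that*
$$\Big|\int_Wf\,dm\Big|\le \kappa\max_{s\in S}\|sf-f\|\qquad\text{for all }f\in L^2(G).$$

*Proof.* By induction $W^n\subset W^{n+1}\subset S^nW$. As $W$ is symmetric, it follows that
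$$W^n\subset S_nW,\qquad\text{where } S_n=S^n\cap W^{n+1}. \tag{1}$$

*Scales.* Let $q=5^4$ and $k\geq0$. The four ratios $v(5R)/v(R)$, for $R\in\{q^k,5q^k,25q^k,125q^k\}$, have product $v(q^{k+1})/v(q^k)$. So one of these four values, which we call $R_k$, satisfies
$$\frac{v(5R_k)}{v(R_k)}\le\Big(\frac{v(q^{k+1})}{v(q^k)}\Big)^{1/4}. \tag{2}$$
Note that $5R_k\le q^{k+1}\le R_{k+1}$.

*Sets.* We define compact sets $C_k\subset W^{2R_k}$, starting with $C_0=W$. Given $C_k$, let $A_k$ be a maximal subset of $S_{R_{k+1}}$ such that the translates $aC_k$, $a\in A_k$, are pairwise disjoint. Put
$$C_{k+1}=A_kC_k\subset W^{R_{k+1}+1+2R_k}\subset W^{2R_{k+1}}.$$
By maximality, $S_{R_{k+1}}\subset A_kC_kC_k^{-1}\subset A_kW^{4R_k}$. Now (1) gives $W^{R_{k+1}}\subset A_kW^{5R_k}$, and so
$$m(C_{k+1})=|A_k|\,m(C_k)\ge\frac{v(R_{k+1})}{v(5R_k)}\,m(C_k).$$
Together with (2), this shows that $v(q^k)^{1/4}\,m(C_k)/v(R_k)$ is nondecreasing in $k$. Since $R_k\ge q^k$, there are $c_1,c_2>0$ with
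$$m(C_k)\ge c_1v(q^k)^{3/4}\ge c_2\,q^{9k/4}. \tag{3}$$

*Averages.* Let $\alpha_k(f)$ be the mean value of $f$ on $C_k$. By Cauchy–Schwarz, $|\alpha_k(f)|\le m(C_k)^{-1/2}\|f\|$. In particular $\alpha_k(f)\to0$.

Let $\varepsilon=\max_{s\in S}\|sf-f\|$. Each $a\in A_k$ is a product of $R_{k+1}$ elements of $S$, so
$$\|a^{-1}f-f\|=\|af-f\|\le R_{k+1}\varepsilon\le q^{k+2}\varepsilon.$$
Since $C_{k+1}$ is the disjoint union of the sets $aC_k$,
$$|\alpha_{k+1}(f)-\alpha_k(f)|=\Big|\frac1{|A_k|}\sum_{a\in A_k}\alpha_k(a^{-1}f-f)\Big|\le \frac{q^{k+2}\varepsilon}{m(C_k)^{1/2}}.$$
By (3), the right side is at most $c_2^{-1/2}q^{2-k/8}\varepsilon$. Summing over $k$ bounds $|\alpha_0(f)|$ by a constant times $\varepsilon$. ∎

*Proof of Theorem 2.* Take $f_j$ and $D$ from Lemma 4. Since $D$ is dense and $W^2$ is compact, there is a finite set $S\subset D$ with $W^2\subset SW$. If $\liminf v(n)/n^3>0$, then Lemma 5 gives $1\le\kappa\max_{s\in S}\|sf_j-f_j\|\to0$, which is absurd. ∎

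## 3. Subcubic groups

Open subgroups of subcubic groups are subcubic, because Haar measure restricts to Haar measure.

We also need a standard remark about an open subgroup $H\subset G$ of finite index. Let $T\ni e$ be a set of representatives of the cosets $Hg$. For a compact symmetric neighbourhood $W$ of $e$, put $W'=H\cap TWT^{-1}$. Then $TW\subset W'T$, so
$$W^n\subset (W')^nT\qquad(n\geq1). \tag{4}$$
Hence $H$ is compactly generated if $G$ is, and $G$ has at most quadratic growth if $H$ does.

**Lemma 6.** *Let a subcubic group $G$ act on a topological space $X$. Let $B\subset X$ be open and nonempty, and let $S\subset G$ be finite. Then there is no $c>0$ such that, for every $n\geq1$, one can find at least $cn^3$ pairwise disjoint sets $gB$ with $g\in S^n$.*

*Proof.* Choose $x\in B$ and a compact neighbourhood $U$ of $e$ with $Ux\subset B$. Let $W$ be a compact symmetric neighbourhood of $e$ containing $S\cup SU$. Disjoint sets $gB$ give disjoint sets $gU\subset W^n$. So we would have $m(W^n)\ge cn^3m(U)$ for all $n$. ∎

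**Lemma 7.** *Let a subcubic group $G$ act on a complete metric space by similarities, not all of which are isometries. Then $G$ has a fixed point.*

*Proof.* Some $a\in G$ is a strict contraction. Let $x$ be its fixed point, and suppose that $gx\ne x$ for some $g\in G$. Then $b=gag^{-1}$ is a strict contraction fixing $gx$. Let $B$ be an open ball containing $x$ and $gx$. After replacing $a$ and $b$ by high powers, $aB$ and $bB$ are disjoint subsets of $B$. The $2^n$ positive words of length $n$ in $a,b$ then send $B$ to pairwise disjoint sets. This contradicts Lemma 6. ∎

## 4. Triangular form

We regard $\mathbb C^d$ as $\mathbb R^{2d}$, so each local field is now either $\mathbb R$ or non-archimedean, of any characteristic. All vector spaces are finite-dimensional.

Let $\chi:H\to\mathbb R_{>0}$ be a homomorphism. Call a representation of $H$ *conformal with ratio $\chi$* if $\|hx\|=\chi(h)\|x\|$ for some norm, required to be Euclidean in the real case and ultrametric otherwise.

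**Lemma 8.** *Let a compactly generated subcubic group $G$ act linearly on a vector space $V\neq0$ over a local field. Then some open subgroup of finite index preserves a nonzero subspace and is conformal on it.*

*Proof.* Let $W$ be a compact symmetric neighbourhood of $e$ that generates $G$. Since $G$ is subcubic, $m(W^{n+1})/m(W^n)\to1$ along a subsequence. Along it, the normalized restrictions $m_n$ of $m$ to $W^n$ satisfy $\|gm_n-m_n\|\to0$ in total variation, for all $g\in W$. Push them to the compact space $\mathbb P(V)$ by an orbit map and take a weak limit point. This gives a $G$-invariant probability measure $\nu$ on $\mathbb P(V)$.

Let $L$ be a subspace of least dimension with $\nu(\mathbb P(L))>0$. Distinct translates of $\mathbb P(L)$ have equal measure and meet in null sets, so there are only finitely many. The stabilizer $H$ of $L$ is thus closed and of finite index, hence open.

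Put $\chi(h)=|\det (h|_L)|^{1/\dim L}$. We claim that $\|h|_L\|/\chi(h)$ is bounded on $H$. Otherwise there are $h_j\in H$ whose matrices on $L$, each divided by its largest entry, converge to a map $\tau\ne0$ with $\det\tau=0$. The kernel and image of $\tau$ are proper subspaces of $L$, so their projectivizations are null. Thus $h_jx\to\tau x$ for almost every $x\in\mathbb P(L)$. By dominated convergence, the $H$-invariant measure $\nu|_{\mathbb P(L)}$ equals its image under $\tau$. It is therefore carried by the null set $\mathbb P(\tau L)$, a contradiction.

In the non-archimedean case, start from any ultrametric norm on $L$ and use the norm $\sup_{h\in H}\|hx\|/\chi(h)$. In the real case, average an inner product over the compact closure of the group $\{\chi(h)^{-1}h|_L:h\in H\}$. ∎

**Proposition 9.** *Let $G$ be a compactly generated, subcubic, closed subgroup of $\prod_iGL(d_i,\mathbb F_i)$. Then some open normal subgroup $H$ of finite index has a proper homomorphism to a group $N\rtimes M$, where $N$ is a simply connected nilpotent real Lie group and $M$ is compact.*

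*Proof.* Apply Lemma 8 to each space $V=\mathbb F_i^{d_i}$, then to the resulting quotient, and so on. Intersect the subgroups obtained and their conjugates. This gives an open normal subgroup $H$ of finite index and, in each $V$, an $H$-invariant flag
$$0=V_0\subset V_1\subset\dots\subset V_r=V$$
whose quotients $Q_j=V_j/V_{j-1}$ are conformal, with ratios $\chi_j$.

*Separating the ratios.* Suppose that $\chi_j\ne\chi_{j+1}$. The group $H$ acts by conjugation on the set of linear sections of $V_{j+1}/V_{j-1}\to Q_{j+1}$. Two sections differ by an element of $\operatorname{Hom}(Q_{j+1},Q_j)$. The operator norm therefore makes this set a complete metric space, on which $h$ is a similarity of ratio $\chi_j(h)/\chi_{j+1}(h)$. By Lemma 7 there is an invariant section. So, by changing $V_j$, we can interchange $Q_j$ and $Q_{j+1}$ in the flag.

Moving all the quotients with ratio $\chi_1$ to the bottom of the flag gives an invariant subspace $V'$. Moving all the others to the bottom instead gives an invariant subspace $V''$ of complementary dimension. A minimal nonzero invariant subspace of $V'\cap V''$ would embed equivariantly in two conformal quotients with different ratios. This is impossible, since any two norms on it are equivalent. Hence $V=V'\oplus V''$.

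By induction, each $V$ is a direct sum of invariant subspaces $Y$, each having an invariant flag whose quotients are conformal with a single ratio $\chi_Y$.

*Non-archimedean summands.* Identify such a summand $Y$ linearly with the direct sum of its quotients $Q_j$, so that each $h\in H$ is a block upper triangular matrix $(h_{ij})$. Choose $\lambda\ge1$ with $\|h_{ij}\|\le\lambda\chi_Y(h)$ for all $i<j$ and all $h$ in a compact symmetric generating set of $H$. Give $Y$ the norm $\|x\|=\max_j\lambda^j\|x_j\|$. The ultrametric inequality gives
$$\|hx\|\le\chi_Y(h)\|x\|\qquad(x\in Y) \tag{5}$$
for $h$ in the generating set, and hence for all $h\in H$.

*The homomorphism.* Let $\rho(h)$ be the direct sum of the real matrices
$$\chi_Y(h)^{-1}h|_Y\quad(Y\text{ real})\qquad\text{and}\qquad\begin{pmatrix}1&\log\chi_Y(h)\\0&1\end{pmatrix}\quad(\text{all }Y).$$
In a suitable basis, all the $\rho(h)$ are block upper triangular with orthogonal diagonal blocks. The group of all such matrices is $N\rtimes M$, where $N$ is the block unitriangular group and $M$ is a product of orthogonal groups.

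If $\rho(h)$ stays in a compact set, then every $\chi_Y(h)^{\pm1}$ stays bounded. So $h$ and $h^{-1}$ stay bounded on every summand $Y$: directly if $Y$ is real, and by (5) otherwise. Since $H$ is closed in $\prod_iGL(d_i,\mathbb F_i)$, it follows that $\rho$ is proper. ∎

## 5. Reduction to the plane

Write $B(x,r)$ for an open Euclidean ball. Affine subspaces are nonempty.

**Lemma 10.** *Let $H$ act by isometries on a Euclidean space $E\neq 0$, preserving no proper affine subspace. Then there are $o\in E$, a finite set $S\subset H$ and $r,\delta>0$ such that*
$$B(o,n\delta)\subset S^nB(o,r)\qquad(n\ge1).$$

*Proof.* Put positive weights $p(h)=p(h^{-1})$ on a countable dense symmetric subset of $H$. Choose them summable and small enough that
$$F(x)=\sum_hp(h)\,|hx-x|^2$$
is finite. Then $F$ is a nonnegative polynomial of degree at most two, so it attains its minimum at some point $o$. Take $o$ as the origin. The gradient of $|hx-x|^2$ is $2(x-hx)+2(x-h^{-1}x)$, so $\sum_hp(h)\,ho=0$.

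The affine span of the orbit $Ho$ is invariant, hence equal to $E$. So for each unit vector $y$, the numbers $\langle ho,y\rangle$ with $p(h)>0$ are not all zero. Their weighted sum is zero, so one of them is positive. By compactness of the unit sphere, there are a finite set $S\ni e$ and $\delta>0$ such that
$$\max_{s\in S}\langle so,y\rangle\ge2\delta|y|\qquad(y\in E).$$
Choose $r\geq\delta$ with $|so|^2\le 2\delta r$ for all $s\in S$. If $|y|\ge r$, then some $s\in S$ satisfies
$$|s^{-1}y|^2=|y-so|^2\le|y|^2-4\delta|y|+2\delta r\le(|y|-\delta)^2 .$$
Thus at most $n$ elements of $S^{-1}$ bring any point of $B(o,n\delta)$ into $B(o,r)$. ∎

We recall three textbook facts about a connected, simply connected nilpotent Lie group $N$ with Lie algebra $\mathfrak n$. The quotient $N/[N,N]$ is the vector space $\mathfrak n/[\mathfrak n,\mathfrak n]$. The preimage in $N$ of a linear subspace of this quotient is a closed, connected, simply connected subgroup. Every linear complement of $[\mathfrak n,\mathfrak n]$ generates $\mathfrak n$.

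**Proposition 11.** *Suppose that a subcubic group $H$ has a proper homomorphism to a group $N\rtimes M$, where $N$ is a simply connected nilpotent real Lie group and $M$ is compact. Then $H$ has a largest compact normal subgroup $K$, the quotient $H/K$ is isomorphic to a closed subgroup of $\mathbb G_2$, and $H$ has at most quadratic growth.*

*Proof.* Choose such a homomorphism with $\dim N$ least. If $N$ is trivial, then $H$ is compact and we are done. Otherwise $E=N/[N,N]$ is a nonzero vector space. The group $N\rtimes M$ acts on $N$ by $(u,k)x=u\,k(x)$. So it acts on $E$, by isometries for an $M$-invariant inner product.

*Step 1: $H$ preserves no proper affine subspace of $E$.* Let $E'$ be an invariant affine subspace. After conjugating the homomorphism by an element of $N$, we may assume $0\in E'$. The preimage $N'\subset N$ of $E'$ is then an $H$-invariant simply connected subgroup. If $h\in H$ maps to $(u,k)$, then $u=h\cdot e\in N'$, and so $k(N')=N'$. Thus $H$ maps properly to $N'\rtimes M'$, where $M'$ is the stabilizer of $N'$ in $M$. By minimality, $E'=E$.

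*Step 2: $\dim E\le2$.* Apply Lemma 10, and take a maximal disjoint family of balls $gB(o,r)$ with $g\in S^n$. The concentric balls of radius $3r$ cover $B(o,n\delta)$. So the family has at least $(n\delta/(3r))^{\dim E}$ members, and Lemma 6 gives $\dim E\le2$.

*Step 3: $N$ is abelian.* Suppose not. Then $\mathfrak n$ cannot be generated by one element, so $\dim E=2$ and $\bar N=N/[N,[N,N]]$ is the three-dimensional Heisenberg group.

We first find $a,b\in H$ that act on $E$ as linearly independent translations. By Lemma 10, the translates of some bounded set under $H$ cover $E$. The same is then true for every subgroup of finite index.

- If the linear parts of the elements of $H$ form a finite group, then the elements acting as translations form a subgroup of finite index. Their translation vectors therefore span $E$.
- Otherwise some $g\in H$ acts as a rotation through an angle outside $\pi\mathbb Z$. The orientation-preserving elements form a subgroup of index at most two, so one of them, $h$, moves the centre of $g$. Then $a=hgh^{-1}g^{-1}$ acts as a nonzero translation, and $b=gag^{-1}$ acts as an independent one.

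An element of $M$ that acts trivially on $E$ acts trivially on $N$, since it fixes pointwise an $M$-invariant complement of $[\mathfrak n,\mathfrak n]$. So $a$ and $b$ act on $\bar N$ as left translations. In suitable coordinates, they are the translations by the standard generators of the integer Heisenberg group, which is discrete. Hence the $n^3$ elements
$$a^ib^j[a,b]^l\qquad(0\le i,j,l<n)$$
send a fixed small neighbourhood of the identity of $\bar N$ to pairwise disjoint sets. They all lie in $\Sigma^n$, where $\Sigma=\{e,a,b,[a,b]\}^3\subset H$. This contradicts Lemma 6.

*Step 4: conclusion.* Now $N=E$ has dimension at most two, and the composite
$$H\to E\rtimes M\to\operatorname{Isom}(E)\subset\mathbb G_2$$
is proper. So its kernel $K$ is compact, and it identifies $H/K$ with a closed subgroup of $\mathbb G_2$. The fixed points in $E$ of any compact normal subgroup of $H$ form a nonempty invariant affine subspace. By Step 1, that subgroup lies in $K$.

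Finally, let $W\subset H$ be compact. The set $W^no$ lies in a ball of radius $O(n)$. Choose a maximal set $A\subset W^n$ such that the points $ao$, $a\in A$, are at mutual distances greater than $1$. Then $|A|=O(n^2)$ and $W^n\subset A\Omega$, where $\Omega=\{h\in H:|ho-o|\le1\}$ is compact by properness. So $m(W^n)=O(n^2)$. ∎

## 6. Proof of Theorem 1

By Theorem 2, $G$ is subcubic. We use no other consequence of recurrence.

Suppose first that $G$ is compactly generated. Take $H$ from Proposition 9 and $K$ from Proposition 11, so that $H/K$ is isomorphic to a closed subgroup of $\mathbb G_2$. Since $H$ is normal in $G$ and $K$ is its largest compact normal subgroup, $K$ is normal in $G$. Since $H$ has at most quadratic growth, so does $G$, by (4).

In general, any compact neighbourhood $W$ of $e$ generates an open, hence closed, subgroup of $G$. This subgroup is compactly generated and subcubic, so the first case gives $m(W^n)=O(n^2)$. ∎

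## 7. Arbitrary locally compact groups

Linearity was used only in Section 4. For general groups, that section can be replaced by two theorems of Losert, which belong to the locally compact version of Gromov's theory. Let $G$ be generated by a compact symmetric neighbourhood $W$ of $e$.

- **(L1)** If there are $C,d$ with $m(W^n)\le Cn^d$ for infinitely many $n$, then $G$ has polynomial growth. This is Theorem 5.5 of the preprint [Lo4]. It extends the theorem of van den Dries and Wilkie for discrete groups.
- **(L2)** If $G$ has polynomial growth, then it has a maximal compact normal subgroup [Lo2]. The quotient by this subgroup embeds as a closed subgroup of a group $N\rtimes M$, with $N$ a simply connected nilpotent Lie group and $M$ compact [Lo3, Theorem 2].

*Proof of Corollary 3.* Let $G$ be recurrent, and let $G_1$ be a compactly generated open subgroup. By Theorem 2, $G_1$ is subcubic. By (L1) and (L2), it has a proper homomorphism to a group $N\rtimes M$, so Proposition 11 applies to it. Every compact neighbourhood of $e$ lies in such a subgroup $G_1$, which gives the growth bound. If $G$ is compactly generated, take $G_1=G$. ∎

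**Remark (the converse).** It is known that groups of at most quadratic growth are recurrent (see [Ra] and [GR, §2.1]). This is not part of Theorem 1, but we recall the argument for completeness.

Exhaust $G$ by compact symmetric neighbourhoods $W_1\subset W_2\subset\cdots$ of $e$. Let $f$ be the function of the $W_j$-word length that equals $1$ on $[0,1]$, decreases linearly by $1/J$ on each interval $[2^{i-1},2^i]$ for $1\le i\le J$, and vanishes elsewhere. For $g\in W_j$,
$$\|gf-f\|^2\le\sum_{i=1}^J\frac{m(W_j^{2^i})}{(J2^{i-1})^2}=O(1/J).$$
Taking $J$ large gives $f_j\in L^2(G)$, equal to $1$ on $W_1$, with $\|gf_j-f_j\|^2\le1/j$ for all $g\in W_j$.

Let $\mu=\sum_j\varepsilon_j\nu_j$, where $\nu_j$ is a symmetric probability measure with support $W_j$. Choose the weights $\varepsilon_j>0$ with sum $1$ and with $\|f_j\|^2\sum_{i>j}\varepsilon_i\to0$. Then $\mu$ is adapted, its operator $P$ is self-adjoint, and $\langle(1-P)f_j,f_j\rangle\to0$. For a compact neighbourhood $U\subset W_1$ of $e$ and $0<r<1$, Cauchy–Schwarz gives
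$$m(U)^2=\langle f_j,1_U\rangle^2\le\langle(1-rP)f_j,f_j\rangle\,\langle(1-rP)^{-1}1_U,1_U\rangle .$$
Letting $r\to1$ and then $j\to\infty$ shows that $\sum_k\mu^{*k}(UU^{-1})=\infty$ for every such $U$. This is the classical criterion for recurrence [Re, Chapter 3].
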